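# Hybrid Multilinear Hilbert Transforms with Several Resonances

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove $L^p$ bounds, in the open Banach range, for multilinear Hilbert transforms along polynomial curves that combine curvature with arbitrarily many linear modulation symmetries. The result covers every monomial curve without quadratic modulation symmetry. It also covers a 5-linear operator whose boundedness was left open by Vandanjon.

## 1. Introduction

Let $\gamma_1,\dots,\gamma_n$ be distinct nonzero real polynomials vanishing at the origin, and consider
$$T_\gamma(f_1,\dots,f_n)(x)=\mathrm{p.v.}\int_{\mathbb R}\prod_{j=1}^nf_j(x+\gamma_j(t))\,\frac{dt}t .$$
We look for bounds $T_\gamma:L^{p_1}\times\dots\times L^{p_n}\to L^p$ in the range
$$1<p_1,\dots,p_n,p<\infty,\qquad \frac1{p_1}+\dots+\frac1{p_n}=\frac1p.\tag{1.1}$$

Each linear relation among the $\gamma_j$ gives a modulation symmetry of $T_\gamma$. The bilinear Hilbert transform of Lacey and Thiele [LT] has one such symmetry and no curvature. Curves with no symmetry were treated by Hu and Lie [HL] for $n=3$, and by Guo, Li and Zhan [GLZ] for moment curves. See [BK] for the maximal operator. A bound for $(t,2t,3t)$ is announced in [O]; we do not use it.

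*Hybrid* curves have both curvature and symmetries. Benea, Bernicot and Lie [BBL] recently proved bounds, in part of the range (1.1), for
$$\gamma=(\lambda_1t,\ \lambda_2t+\lambda_3t^a,\ \lambda_4t^a),\qquad \lambda_i\neq0,\quad\lambda_1\ne\lambda_2,\quad\lambda_3\neq\lambda_4.\tag{1.2}$$
This curve has a one-parameter group of symmetries. Hybrid curves with more symmetries are a motivation for Vandanjon's extension [V] of the Muscalu–Tao–Thiele theorem [MTT] to degenerate singularities. That paper records as open the boundedness of
$$\mathrm{p.v.}\int f_1(x-t^3-2t^5)f_2(x+t^3)f_3(x-t^5)f_4(x-t)f_5(x+t)\,\frac{dt}t.\tag{1.3}$$
Two tools are needed here: bounds for *anisotropic* multipliers of rank at least two, and a smoothing inequality for patterns containing several three-term progressions. We prove both.

The *order* of a nonzero polynomial at $\star\in\{0,\infty\}$ is its order of vanishing if $\star=0$ and its degree if $\star=\infty$. Its *leading* monomial at $\star$ is the monomial of that order.

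**Definition 1.1.** A set $V$ of polynomials is *admissible at* $\star$ if $V=V_d$, where
$$V_0=\{0\},\qquad V_i=V_{i-1}\cup\{R_i+cq_i:\ c\in C_i\},$$
and the following hold.

- (a) $R_i\in V_{i-1}$, and $C_i\subset\mathbb R\setminus\{0\}$ has one or two elements.
- (b) The $q_i$ are nonzero polynomials vanishing at $0$, and $q_i(t)/q_{i+1}(t)\to0$ as $t\to\star$.
- (c) If $\#C_i=2$, no $q_{i'}$ has order twice that of $q_i$.

We call $V_i\setminus V_{i-1}$ the $i$-th *level*.

**Theorem 1.2.** *Suppose that $\{\gamma_1,\dots,\gamma_n\}$ is contained in a set admissible at $0$ and in a set admissible at $\infty$. Then $T_\gamma$ is bounded in the range (1.1), uniformly over truncations $\varepsilon<|t|<M$.*

**Corollary 1.3.** *The following are bounded in the whole range (1.1):*

1. *the operator (1.3);*
2. *$T_\gamma$ for every monomial curve $\gamma_j=b_jt^{a_j}$ in which no exponent occurs three times and no exponent is twice a repeated exponent;*
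3. *$T_\gamma$ for the curves (1.2), with $a\ge3$ an integer;*
4. *$T_\gamma$ when the $\gamma_j$ have distinct degrees and distinct orders of vanishing.*

The hypothesis in (2) says exactly that there is no quadratic modulation symmetry. We prove nothing about curves with such a symmetry, for instance $(t,-t,t^2)$. We also do not treat $p\le1$, or the noninteger exponents allowed in [BBL].

Section 2 deduces the corollary. Section 3 reduces Theorem 1.2 to three estimates. Section 4 collects facts on wave packets with shifts, following [Pa, BD]. Section 5 bounds the anisotropic model form by adding one level at a time. Its main lemma uses jump counting in the spirit of Bourgain [Bo]. Section 6 reduces the smoothing inequality to a sublevel set estimate, a strategy used in [CDR]. Section 7 proves that estimate, using Bergelson's PET induction [Be] and degree lowering, an idea of Peluse and Prendiville [PP].

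We write $e(x)=e^{2\pi ix}$ and $\tilde\chi_I=(1+\operatorname{dist}(\cdot,I)/|I|)^{-1}$. The class $X(E)$ consists of the functions bounded by $1_E$. Constants $C,c>0$ depend on the polynomials and exponents, and may change from line to line.

## 2. Examples of admissible sets

*Proof of Corollary 1.3.* For (1.3), the following triples $(R_i,q_i,C_i)$ work:
$$\star=0:\quad(0,t^5,\{-1\}),\quad(-t^5,\,t^3+t^5,\{\pm1\}),\quad(0,t,\{\pm1\});$$
$$\star=\infty:\quad(0,t,\{\pm1\}),\quad(0,t^3,\{1\}),\quad(t^3,\,t^5+t^3,\{-1,-2\}).$$
Condition (c) holds because all orders are odd. For (2) and (4), take all $R_i=0$.

For (3) at $0$, the polynomial $R=(\lambda_1\gamma_2-\lambda_2\gamma_1)/(\lambda_1-\lambda_2)$ is a multiple of $t^a$. Moreover $\gamma_i-R=\lambda_i(\gamma_1-\gamma_2)/(\lambda_1-\lambda_2)$ for $i=1,2$. So take $V_1=\{0,\gamma_3,R\}$ and $V_2=V_1\cup\{\gamma_1,\gamma_2\}$. At $\infty$, exchange the roles of $t$ and $t^a$. ∎

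The nonzero elements $v_1,\dots,v_n$ of an admissible set have the following property at $\star$.

**(H)** Their leading monomials are distinct, and at most two have the same order. If two have order $a$, no element of their span has order $2a$.

We call an order *more dominant* if it is larger ($\star=\infty$) or smaller ($\star=0$).

**Lemma 2.1.** *Assume (H). If $\sum\theta_jv_j=0$ and $\sum\theta_jv_j^2\in\operatorname{span}(v_j)$, then $\theta=0$.*

*Proof.* Otherwise let $a$ be the most dominant order with some $\theta_j\ne0$. Two polynomials must have this order, and their leading coefficients satisfy $\theta_1c_1+\theta_2c_2=0$. Then $\theta_1c_1^2+\theta_2c_2^2\neq0$, so $\sum\theta_jv_j^2$ has order $2a$. This contradicts (H). ∎

Hence the curves in Corollary 1.3(2) have no quadratic symmetry. Conversely, both excluded configurations have one. Indeed, a nontrivial combination of $x^2$, $(x+b_1t^a)^2$ and $(x+b_2t^a)^2$ equals $t^{2a}$.

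## 3. Reduction to a model form

Fix $\star$ and an admissible set $V$ containing the $\gamma_j$. Deleting a point that is neither $0$, nor a $\gamma_j$, nor an $R_i$ preserves admissibility. So we assume there is no such point.

Attach a function $f_v$ to each $v\in V$: the dual function to $0$, the inputs to the $\gamma_j$, and the constant $1$ to the remaining points. A *Hölder tuple* satisfies $\sum1/p_v=1$ and $1<p_v<\infty$, with one exception: $p_v=\infty$ and $f_v=1$ is allowed when $v\neq0$ is one of the $R_i$. Put $\|\mathbf f\|=\prod\|f_v\|_{p_v}$.

**Remark 3.1.** Let $f_v\in X(E_v)$ whenever $p_v<\infty$, and set
$$E=\bigcup E_v,\qquad A=|E|/\min|E_v|,\qquad\Theta=\prod|E_v|^{1/p_v}.$$
Suppose a form is bounded by $B\log^C(2A)\,\Theta$ for all Hölder tuples. Perturbing the tuple replaces the logarithm by $A^{-c}$. Multilinear interpolation [Th, Ch. 3] then gives the bound $CB\|\mathbf f\|$. If the form is also at most $\varepsilon|E|$, the same argument gives $CB^{1-\theta}\varepsilon^\theta\|\mathbf f\|$ for some $\theta>0$.

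### 3.1. Rescaling

Write $1/t=\sum_k2^k\rho(2^kt)$, with $\rho$ smooth, odd and supported in $\frac12\le|s|\le2$. Boundedly many scales, and the edges of a truncation, are handled by Hölder's inequality. So $k$ will range over a finite interval. It lies in $[k_0,\infty)$ if $\star=0$ and in $(-\infty,-k_0]$ if $\star=\infty$, with $k_0$ large.

Normalize $q_i$ to have leading monomial $t^{a_i}$, and put
$$\sigma_i=2^{-a_ik},\qquad\text{so that}\qquad\sigma_i\le2^{-|k|}\sigma_{i+1}.$$
For $v=\sum\alpha_iq_i$ and $u\in\mathbb R^d$, write $v[u]=\sum\alpha_i\sigma_iu_i$. The curve $\mathbf q(s)=(q_i(2^{-k}s)/\sigma_i)_i$ is an $O(2^{-|k|})$ perturbation of $(s^{a_i})_i$, and $v(2^{-k}s)=v[\mathbf q(s)]$.

For $w$ supported in $\frac12\le|s|\le2$, let $\mu_w$ be the image of $w(s)ds$ under $\mathbf q$. Define
$$\Lambda_k(\nu)=\iint\prod_{v\in V}f_v(x+v[u])\,d\nu(u)\,dx .$$
It suffices to prove
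$$\sum_k|\Lambda_k(\mu_\rho)|\lesssim\|\mathbf f\|.\tag{3.1}$$

Let $\hat\phi$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
$$\phi_j=2^j\phi(2^j\cdot),\quad\psi_j=\phi_j-\phi_{j-1},\quad\Phi_\lambda(u)=\prod_i\lambda\phi(\lambda u_i),\quad\Psi_\lambda=\Phi_\lambda-\Phi_{\lambda/2}.$$

### 3.2. Three estimates

**Theorem 3.2 (smoothing).** *Let $|f_v|\le1$ for all $v$, with one of these functions supported in an interval of length $\sigma_d$. Then for $\lambda\ge2$, uniformly in $k$,*
$$|\Lambda_k(\mu_w*\Psi_\lambda)|\lesssim e^{-(\log\lambda)^c}\|w\|_{C^1}\,\sigma_d .$$

This implies
$$|\Lambda_k(\mu_w*\Psi_\lambda)|\lesssim e^{-(\log\lambda)^c}\|w\|_{C^1}\|\mathbf f\|.\tag{3.2}$$
Indeed, take $f_v\in X(E_v)$ and discard the tail $|u|>1$ of $\Psi_\lambda$. The variable $u_d$ has bounded density, so an interval $I$ of length $\sigma_d$ contributes $O(|E\cap CI|^2/|I|)$. Take the geometric mean with Theorem 3.2, sum over $I$, and use Remark 3.1.

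Translations in $u$ can be absorbed into the functions. So both bounds hold with $\Psi_\lambda$ replaced by any $\kappa$ with spectrum in $|\xi|\sim\lambda$, at the cost of $\|\kappa\|_1$.

Let $m\ge1$. A *kernel of order $m$* is a tensor product of $d$ factors of the following two types, at least one of them annular.

- A *low* factor is $\phi_j$, with $|j|\le m$.
- An *annular* factor is $2^j\psi(2^j(u-z))$, with $|j|\le m$ and $|z|\le C$. Here $\psi$ ranges over a fixed bounded set of Schwartz functions with spectrum in $\frac12\le|\xi|\le2$.

Let $(\chi_J)$ be a smooth partition of unity adapted to a grid of intervals $J$ of length $2^{|k|/2}\sigma_d$. Let $\Lambda_{k,J}$ be $\Lambda_k$ with $\chi_J(x)$ inserted.

**Theorem 3.3 (model form).** *With $C_0$ large and the supremum over kernels of order $m$,*
$$\sum_{|k|\ge C_0m}\ \sum_J\ \sup_\kappa|\Lambda_{k,J}(\kappa)|\lesssim m^C\|\mathbf f\| .$$

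For these $k$, the shifts $v[u]$ are essentially of size $2^m\sigma_d\ll|J|$. Hölder's inequality near each $J$ therefore bounds a single scale by $C\|\mathbf f\|$. It also shows that the following two changes cost $O(2^{-c|k|})\|\mathbf f\|$:

- moving $\chi_J$ to another point of $V$;
- treating as constant a multiplier that varies by $2^{-c|k|}$ near $J$.

Such errors sum to $O(2^{-m})\|\mathbf f\|$, and we ignore them.

Now use the identity
$$\delta_z=\phi+\sum_{j\le0}\big(\psi_j(\cdot-z)-\psi_j\big)+\sum_{j\ge1}\psi_j(\cdot-z)$$
in each coordinate of $\mathbf q(s)$, labelling the first term by $j=*$. This gives
$$\mu_\rho=\sum_{\mathbf j}\nu^{\mathbf j},\qquad\nu^{\mathbf j}=\int\kappa^{\mathbf j,s}\rho(s)\,ds,\qquad \mathbf j\in(\mathbb Z\cup\{*\})^d.$$
The term $\mathbf j=(*,\dots,*)$ vanishes because $\int\rho=0$. Every other $\kappa^{\mathbf j,s}$ is a kernel of order $m=\max(1,\max|j_i|)$.

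**Proposition 3.4.** *If at least two of the $j_i$ differ from $*$ and $\max j_i=m$, then*
$$\sum_{|k|\ge C_0m}\sum_J|\Lambda_{k,J}(\nu^{\mathbf j})|\lesssim e^{-m^c}\|\mathbf f\|.$$

The single scale bounds apply to such $\nu^{\mathbf j}$. To see this, expand each unshifted factor as $\phi=\sum_r\frac{z^r}{r!}\phi^{(r)}(\cdot-z)$, and likewise for $\psi_j$ with $j\le0$. Then $\nu^{\mathbf j}$ is a sum of measures $\mu_w*\kappa$. The kernels have spectrum in $|\xi|\sim2^m$, and $\sum\|w\|_{C^1}\|\kappa\|_1\lesssim1$.

### 3.3. Proof of Theorem 1.2

Theorem 3.3 handles the terms with $m=1$. If some $j_i=-m$, then $\kappa^{\mathbf j,s}$ is $O(2^{-m})$ times a kernel of order $m$. If only one $j_i$ differs from $*$ and it equals $m$, the same is true of $\nu^{\mathbf j}$. This is because each one-dimensional marginal of $\mu_\rho$ is smooth.

In both cases Theorem 3.3, with Hölder's inequality for $|k|<C_0m$, gives the bound $m^C2^{-m}\|\mathbf f\|$. In the remaining case, Proposition 3.4 and (3.2) give $me^{-m^c}\|\mathbf f\|$. There are $O(m^d)$ indices $\mathbf j$ for each $m$, so (3.1) follows. ∎

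## 4. Trees and shifted wave packets

Let $R=R_d$ and $C_d=\{c_1,c_2\}$, and let $f,g$ be the functions on the top level. If that level has one point, take $g=1$, $p_g=\infty$ and $c_2=2c_1$. In Sections 4 and 5 we put $1/p=1/p_f+1/p_g$ and
$$B_k[\kappa](y)=\int f(y+c_1\sigma_du)\,g(y+c_2\sigma_du)\,\kappa(u)\,du .$$

Fix $|j|\le m$ and let $r_k=2^{-j}\sigma_d$. Suppose $\kappa$ is annular with parameters $j,z$. The usual discretization [Th; MS, Ch. 6] writes $B_k[\kappa]$ as an absolutely convergent combination of sums
$$\sum_{|I_P|=r_k}a_P\phi_P^3,\qquad a_P=|I_P|^{-1/2}\langle f,\phi_P^1\rangle\langle g,\phi_P^2\rangle .$$
The tri-tiles $P$ belong to boundedly many fixed sparse collections of rank one. The $L^2$-normalized packet $\phi_P^3$ is adapted to $I_P$. For $i=1,2$, the packet $\phi_P^i$ is adapted to a dyadic interval $I_P^i$ of the same length, near $I_P+c_i\sigma_dz$.

We let $z$ depend on $k$ and on the interval $J$ near $I_P$. Here $|k|\ge C_0m$, and $J$ runs over a well separated family.

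Without shifts, the following facts are standard [MTT; MS, Ch. 6; see also V, §4]. We use the terminology of these references.

- **(S1)** The size of $f$ is $\lesssim\sup_P|I_P|^{-1}\int|f|\tilde\chi_{I_P}^M$.
- **(S2)** After removing trees with $\sum|I_T|\lesssim4^n\|f\|_2^2$, the size of $f$ is at most $2^{-n}$. If $|f|\le1$, these trees also satisfy $\sum_{I_T\subset I}|I_T|\lesssim4^n|I|$ for all $I$.
- **(S3)** A tree splits into boundedly many trees that are lacunary in two indices. It contributes to the trilinear form at most $C|I_T|$ times the product of the three sizes.

Together they give the size–energy bound $\prod_i\mathrm{size}_i^{\theta_i}\|f_i\|_2^{1-\theta_i}$, for $0<\theta_i<1$ with $\sum\theta_i=1$.

**Lemma 4.1.**

*(i)* $\displaystyle\sum_P|a_P\langle h,\phi_P^3\rangle|\lesssim m^C\|f\|_{p_f}\|g\|_{p_g}\|h\|_{p'}$.

*(ii) Let $f\in X(E)$, and let $g\in X(E)$ or $g=1$. The tri-tiles split into collections $\mathbb P_n$, $n\ge0$. Each is a disjoint union of trees with*
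$$\sum|I_T|\lesssim m4^n|E|,\qquad\Big\|\sum\tilde\chi_{I_T}^2\Big\|_2\lesssim2^{C(m+n)}|E|^{1/2},$$
*and*
$$\sum_{P\in\mathbb P_n}|a_P\langle h,\phi_P^3\rangle|\lesssim m^C2^{-cn}|E|^{1/p}\|h\|_{p'}.$$

*Proof.* For a dyadic interval $I$, the intervals $I_P^i$ with $I_P\subset I$ are covered by $O(m)$ dyadic intervals of length $|I|$. Indeed, those with $|I_P|\le c2^{-m}|I|$ lie in $3I$. At each of the other $O(m)$ scales, the shift is constant on $I$. The same is true of the inverse shift.

So a tree becomes, after shifting in either direction, a union of $O(m)$ trees with the same frequency and top length. Apply (S1) and (S2) to each function at its own position and shift back. Sizes and tree counts grow by a factor $O(m)$. Hence the size–energy bound holds with constant $m^C$.

For (i), run the usual restricted weak type argument. Enlarge its exceptional set $\Omega$ by all intervals whose shift lies in $\Omega$. This multiplies the measure by $O(m)$, which we compensate by raising the threshold. Up to a constant, a tile lies at least as deep in the new set as its shift lies in $\Omega$. So the usual size estimates lose only $m^C$, and interpolation gives (i).

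For (ii), let $\mathbb P_n$ consist of the tiles removed at step $n$ of (S2), for $f$ or for $g$. The $L^2$ bound follows from the packing condition and the Fefferman–Stein inequality. For $h\in X(G)$, the size–energy bound with $\theta_i=1/3$ gives $m^C2^{-2n/3}|E|^{2/3}|G|^{1/3}$. Interpolate this with (i).

If $g=1$, select trees for $f$ only. All relevant tiles then lie in trees of frequency $0$, whose tops may be taken disjoint. The John–Nirenberg inequality gives the $L^4$ bound $m^C2^{-n}(4^n|E|)^{1/4}$, and we interpolate again. ∎

**Lemma 4.2.** *Let $f,g$ be as in (ii) and $0<\eta<1$. There are sets $F_k$, independent of $\kappa$, with $\sum_k|F_k|\lesssim m\eta^{-4}|E|$ and the following property. If $|I_P|=r_k$ and $|a_P|>C\eta|I_P|^{1/2}$, then $I_P^1$ or $I_P^2$ lies in $F_k$.*

*Proof.* Call an unshifted tile *big* for a function if some adapted packet has coefficient larger than $\eta|I_P|^{1/2}$. By (S2), the tri-tiles big for $f$ lie in trees with $\sum|I_T|\lesssim\eta^{-2}|E|$. For each such tree $T$, put two kinds of intervals into the sets $F_k$.

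- Take all dyadic subintervals of $I_T$ of length $r_k\ge c2^{-m}|I_T|$. Their total length is $O(m|I_T|)$.
- Consider the tri-tiles over $3I_T$ having the frequencies of a tri-tile of $T$. Take the intervals of those that are lacunary in index 1 and big for $f$, or lacunary in index 2 and big for $g$. By (S1), their total length is $O(\eta^{-2}|I_T|)$.

If $|a_P|$ is as stated, both shifted tiles are big, since $|f|,|g|\le1$. The first belongs to some $T$. Either its interval is of the first kind, or both shifted intervals lie in $3I_T$. In the latter case one of the indices $1,2$ is lacunary. ∎

## 5. $L^p$ bounds for the model form

We use the notation of Remark 3.1. Write $\Theta=\Theta'\Theta''$, where $\Theta''$ collects the factors from the top level. For a kernel $\kappa'$ on $\mathbb R^{d-1}$, put
$$X_k[\kappa'](y)=\int\prod_{v\in V_{d-1}}f_v(y+(v-R)[u'])\,\kappa'(u')\,du'.$$
Then $\Lambda_k(\kappa'\otimes\kappa)=\int X_k[\kappa']B_k[\kappa]$. Moreover $\int X_k[\kappa']h$ is the form attached to $V_{d-1}$, with $f_R$ replaced by $f_Rh$.

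Let $J'$ run over the grid attached to $V_{d-1}$, so that $|J'|\le2^{m-|k|/2}r_k$. We consider sequences $(X_l)$ with the following properties, for some $\Gamma\ge2^{-m}$.

- **(X1)** $\sum_{l,J'}|\int X_lh\chi_{J'}|\le\Gamma\Theta'\|h\|_p$.
- **(X2)** $\sum_l\sum_{J'\subset I}|\int X_lh\chi_{J'}|\lesssim m^C|I|$ for all intervals $I$ and all $|h|\le1$.
- **(X3)** $\|X_l\|_\infty\lesssim1$ and $\|X_l\|_{p'}\lesssim\Theta'$.

### 5.1. A paraproduct estimate

**Lemma 5.1.** *Let $Y_k=\sum_J\epsilon_{k,J}\chi_JB_k[\kappa_{k,J}]$, where $|\epsilon_{k,J}|\le1$ and the $\kappa_{k,J}$ are annular with the same $j$. Then*
$$\Big\|\sum_kY_k\Big\|_p\lesssim m^C\log(2A)\,\Theta'',\tag{5.1}$$
$$\Big|\sum_{k\le l}\int Y_kX_l\Big|\lesssim\Gamma m^C\log^3(2A)\,\Theta .\tag{5.2}$$

*Proof.* **Step 1: reduction to one collection.** By (X1), a sequence $(Y_k')$ contributes at most $\Gamma\Theta'\sum\|Y_k'\|_p$ to (5.2). Since $\|Y_k\|_p\lesssim\Theta''$, we may drop the scales $|k|\le C(m+\log A)$.

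Split the $J$ into separated families, discretize, and replace $\chi_J$ by its value at the centre of $I_P$. By Bessel's inequality, the error at scale $k$ is $O(2^{Cm-|k|/2})$ times the maximal function of $1_E$. These errors are summable. Lemma 4.1(i) now gives (5.1).

Restrict to one collection $\mathbb P_n$ and put $N=2^{m+n+1}A$. Let $U$ be the supremum of $\|\sum_{\mathbb P_n}\epsilon_Pa_P\phi_P^3\|_p$ over $|\epsilon_P|\le1$. By Lemma 4.1,
$$U\lesssim m^C\min(1,A2^{-cn})\,\Theta''.$$
Restrict $k$ to a residue class modulo an integer $L_0\sim\log N$, chosen below. We show that such a piece contributes
$$O(\Gamma\Theta'U\log N+N^{-3}|E|).\tag{5.3}$$
Summing over the classes and over $n$ then gives (5.2). By (X1) we may also drop the scales $|l|\le C\log N$.

**Step 2: stopping intervals.** Write $Y_k=\sum_Te(\xi_Tx)y_{T,k}$, where $\xi_T$ is the output frequency of the tree $T$. Put $c_{T,l}=\sum_{k\le l}y_{T,k}$ and $c_T^*=\sup_l|c_{T,l}|$. Let $\mathcal N_\eta(x)$ count the jumps of size $\eta$ of $l\mapsto c_{T,l}(x)$. Then
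$$|y_{T,k}|+r_k|y_{T,k}'|\lesssim\tilde\chi_{I_T}^{10},\qquad\|c_T^*\tilde\chi_{I_T}^{-4}\|_2\le N^C|I_T|^{1/2},\qquad\int\mathcal N_\eta\le N^C\eta^{-2}|I_T|.\tag{5.4}$$
The first bound holds because $|a_P|\lesssim|I_P|^{1/2}$. For the other two there are two cases.

- If $T$ is lacunary in index 3, the $c_{T,l}$ are convolutions of the full sum with dilates of one bump function. The maximal theorem and the jump inequality [Bo, JSW] apply.
- Otherwise $\sum_k|y_{T,k}|$ is bounded by a product of two square functions of $f$ and $g$.

The shifts cost at most $2^{Cm}$ in both cases.

Let $\eta=N^{-C_1}$. For each $T$, select dyadic intervals from large to small. Select $S$, of length $r_l$, if $\sup_S|c_{T,l}-c_{T,l'}|>\eta$. Here $l'$ is the scale of the last selected interval containing $S$, and $c_{T,l'}=0$ if there is none.

Since $|c_{T,l}'|\lesssim1/r_l$, the difference exceeds $\eta/2$ on a part of $S$ of measure $\gtrsim\eta|S|$. By (5.4), the set $\mathcal S$ of all selected intervals satisfies $\sum|S|\le N^{C}\eta^{-3}|E|$.

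Let $K=N^{C_2}$ and $\Omega=\{\sum_{\mathcal S}1_{3S}>K\}$, so that $|\Omega|\lesssim N^C\eta^{-3}K^{-1}|E|$. Delete from $\mathcal S$ the intervals contained in $\Omega$. Then $\sum_{\mathcal S}1_S\le K$ everywhere. With smooth bumps $1_S\le\vartheta_S\le1_{3S}$, define
$$\tau_l=\sum_{S\in\mathcal S,\ |S|\ge r_l}\vartheta_S,\qquad\text{so that}\quad|\tau_l'|\lesssim1/r_l .$$

Let $Z$ be a smooth function that increases from $0$ to $1$ on $[0,1]$, equals $1$ on $[1,K]$, and decreases to $0$ on $[K,2K]$. We can arrange $\int|\hat Z(\theta)|(1+|\theta|)^2d\theta\lesssim\log N$. Since $Z(\tau_l-\tau_{k-1})=0$ for $k>l$,
$$\sum_{k\le l}Y_k=\int\hat Z(\theta)\,e(\theta\tau_l)\,h_\theta\,d\theta+\sum_Te(\xi_Tx)\,\tilde c_{T,l},\tag{5.5}$$
where
$$h_\theta=\sum_ke(-\theta\tau_{k-1})Y_k,\qquad\tilde c_{T,l}=\sum_{k\le l}\big(1-Z(\tau_l-\tau_{k-1})\big)y_{T,k}.$$

**Step 3: the first term of (5.5).** The function $h_\theta$ does not depend on $l$. The intervals occurring in $\tau_{k-1}$ have length at least $2^{L_0}r_k$. So freezing $\tau_{k-1}$ at the centre of each $I_P$ changes $h_\theta$ by $O(|\theta|2^{-L_0}\sum_S\tilde\chi_S^2)$. For $L_0$ a large multiple of $\log N$, this gives
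$$\|h_\theta\|_p\le U+|\theta|N^{-C_3}|E|^{1/p},$$
with $C_3$ as large as we wish.

The factor $e(\theta\tau_l)$ varies by $O(|\theta|2^{m-|l|/2})$ near each $J'$. By (X1) and (X3),
$$\sum_l\Big|\int X_l\,e(\theta\tau_l)h_\theta\Big|\lesssim(1+|\theta|)\,\Gamma\Theta'\|h_\theta\|_p .$$
Integrating in $\theta$ gives a contribution within (5.3).

**Step 4: the second term.** Summation by parts and (5.4) give
$$|\tilde c_{T,l}|\lesssim c_T^*,\qquad r_l|\tilde c_{T,l}'|\lesssim c_T^*+\tilde\chi_{I_T}^{10}.$$
Let $x\notin\Omega$. The weights in $\tilde c_{T,l}(x)$ are monotone in $k$. They vanish if $x$ lies in a selected interval with scale in $[k,l]$. Hence $|\tilde c_{T,l}(x)|\le2\eta$.

On the support of each $\chi_{J'}$, replace $\tilde c_{T,l}$ by its value of least modulus there. This costs $2^{-|l|/2}N^C|I_T|$ at scale $l$, which is acceptable. Carleson's embedding lemma and (X2), with $h=e(\xi_T\cdot)$, bound what remains by
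$$m^C\sum_T\int\big(\min(\eta,c_T^*)+1_\Omega c_T^*\big)\lesssim N^C\big(\eta^{1/2}|E|+|E|^{3/4}|\Omega|^{1/4}\big).$$
Here we used (5.4), Lemma 4.1(ii) and Cauchy–Schwarz. Choosing $C_1$ and then $C_2$ large gives (5.3). ∎

### 5.2. Proof of Theorem 3.3

We induct on $d$. By Remark 3.1, a bound $m^C\log^3(2A)\Theta$ suffices. Move the cutoffs to the point $R$.

For each $(k,J)$, choose a kernel $\kappa'_{k,J}\otimes\kappa_{k,J}$ that nearly attains the supremum, and a unimodular $\epsilon_{k,J}$ that removes the absolute value. At a cost $m^C$, fix the type and the parameter $j$ of every factor. Restrict $J$ to a well separated family. For $d=1$, the theorem is now (5.1).

Let $d\ge2$, and suppose $\kappa'$ has an annular factor. Consider any sequence $X_k=\sum_J\tilde\epsilon_{k,J}\tilde\chi_J'X_k[\kappa'_{k,J}]$, where $|\tilde\epsilon_{k,J}|\le1$ and $\tilde\chi'_J$ is a compactly supported bump at $J$. It satisfies (X1) with $\Gamma=Cm^C$, by the induction hypothesis. It satisfies (X2) by the same hypothesis, applied to the functions restricted to $5I$. Property (X3) is clear. There are three cases.

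*Both $\kappa'$ and $\kappa$ contain an annular factor.* The sum has the form $\sum_k\int X_kY_k$. With independent random signs, it equals
$$\mathbb E\sum_l\pm_l\int X_l\sum_k\pm_kY_k .$$
Apply (X1) and (5.1).

*The factor $\kappa=\phi_j$ is low.* Put the coefficients and cutoffs into $X_l$. If $k_1$ is the first scale, then
$$B_l[\phi_j]=B_{k_1}[\phi_j]+\sum_{k_1<k\le l}B_k[\phi_j-\phi_{j-a_d}].$$
The first term is a fixed function, covered by (X1). The kernel in the second is a bounded sum of annular factors, so (5.2) applies.

*All factors of $\kappa'$ are low.* Put the coefficients and cutoffs into $Y_k$. If $k_2$ is the last scale, then
$$X_k[\kappa']=X_{k_2}[\kappa']+\sum_{k\le l<k_2}\big(X_l[\kappa']-X_{l+1}[\kappa']\big).$$
Use (5.1) for the first term. Each difference is a bounded sum of expressions $X_l[\kappa'']$ with $\kappa''$ of order $m+O(1)$. So (5.2) applies to the rest. ∎

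### 5.3. Proof of Proposition 3.4

We induct on $d$. If $j_d=*$, argue as in the second case above. Now (X1) holds with $\Gamma=Ce^{-m^c}$ by induction, and (X2) follows from Theorem 3.3.

Let $j_d\neq*$. By Theorem 3.3 and Remark 3.1, it suffices to take all $E_v=E$ and prove the bound $e^{-m^c}|E|$. After linearization, the sum is
$$\sum_k\int\rho(s)\int\epsilon_kX_k^sY_k^s\,dx\,ds,\qquad\epsilon_k=\sum_J\epsilon_{k,J}\chi_J .$$
Here $X_k^s$ and $Y_k^s$ come from the two parts of $\kappa^{\mathbf j,s}$. Each part has an annular factor.

Let $\beta$ be small, $\eta=\beta^3$, and let $F_k$ be given by Lemma 4.2. Let $D_k$ be the convolution of $1_{F_k}$ with the $L^1$-normalized dilate of $(1+|x|)^{-10}$ to scale $\max(r_k,\sigma_d)$. Put $b_k=\min(1,\beta^{-14}D_k)$, and split $\epsilon_k=\epsilon_kb_k+\epsilon_k(1-b_k)$.

For the first part, apply Theorem 3.2 on each interval of length $\sigma_d$. This gives
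$$e^{-m^c}\sum_k\int b_k\lesssim e^{-m^c}m\,\beta^{-26}|E| .$$

For the second part, discretize $Y_k^s$ and divide the tiles into three groups.

*The collections $\mathbb P_n$ with $2^{-n}\le\beta$.* Random signs, (X1) and Lemma 4.1(ii) give $m^C\beta^c|E|$.

*The other tiles with $|a_P|\le C\eta|I_P|^{1/2}$.* They form trees with $\sum|I_T|\lesssim m\beta^{-2}|E|$, on which $|y_{T,k}|\lesssim\eta\tilde\chi_{I_T}^{10}$. As in Step 4, (X2) gives $m^C\eta\beta^{-2}|E|=m^C\beta|E|$.

*The remaining tiles.* By Lemma 4.2 and Bessel's inequality, their sum at scale $k$ is bounded by a function $W_k^s$ with two properties:

- it is comparable to a constant near each $J'$;
- $\int W_k^s|\rho(s)|\,ds\lesssim D_k$.

Explicitly, $W_k^s$ is a sum of two shifted averages of $1_{F_k}$ at scale $r_k$.

Put $G_{k,J'}=\sup_s\|\chi_{J'}X_k^s\|_2$. Theorem 3.3 for $V_{d-1}$ allows $s$ to depend on $(k,J')$. Taking $h\in L^2$ and random signs, it gives $\sum G_{k,J'}^2\lesssim m^C|E|$. Since $D_k\le\beta^{14}$ wherever $b_k\neq1$, Cauchy–Schwarz bounds this group by
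$$m^C|E|^{1/2}\Big(\beta^{14}\sum_k\int D_k\Big)^{1/2}\lesssim m^C\beta|E| .$$

Take $\beta=e^{-m^c/30}$ to conclude. ∎

## 6. The smoothing inequality

We prove Theorem 3.2 by induction on $\#V$. Let $\|w\|_{C^1}=1$, and suppose the form is at least $\delta\sigma_d$, with $\delta<1/2$. We write $\mathcal Q$ for any quantity bounded by $\exp(C\log^C(1/\delta))$. We must show $\lambda\le\mathcal Q$. So we assume that $\lambda$ exceeds every $\mathcal Q$ occurring below, and derive a contradiction.

Discard the tail of $\Psi_\lambda$, restrict the functions to an interval of length $C\sigma_d$, and periodize. Write $\mathbb E_x$ for the mean value. Enumerate $V$ as $v_0=0,v_1,\dots,v_n$ by increasing level, and let $s_j=\sigma_i$ if $v_j$ is on level $i$.

### 6.1. Removing the modulations

For $i=d,\dots,1$ in turn, we arrange that the functions of level $i$ have spectrum in $|\xi|\lesssim\lambda/\sigma_i$. Suppose this is done for the higher levels. The support of $\hat\Psi_\lambda$ then forces $|\sum_{c\in C_i}c\,\xi_c|\lesssim\lambda/\sigma_i$ for the frequencies on level $i$. If this level has one point, a smooth projection finishes the step.

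If it carries two functions $f,g$, their product may be replaced by $\sum_bf_bg_b$. Here $f_b$ and $g_b$ are smooth projections to intervals of length $\sim\lambda/\sigma_i$. These are centred at $c_2\xi_b$ and $-c_1\xi_b$, where the $\xi_b$ form an arithmetic progression. Bessel's inequality gives $\sum_b(|f_b|^2+|g_b|^2)\lesssim1$.

For an interval $I$ of length $\sigma_i$, let $\mathcal B_I$ be the set of $b$ with $\int|f_b|^2\tilde\chi_I^2\ge\beta|I|$. It has $O(1/\beta)$ elements. As functions of $y$, the products $f_b(y+c_1\sigma_iu)g_b(y+c_2\sigma_iu)$ have boundedly overlapping spectra. Use this orthogonality, then integrate over $|u|\le C$. The mean square of the sum over $b\notin\mathcal B_I$, for $y\in I$, is
$$\lesssim|I|^{-2}\sum_{b\notin\mathcal B_I}\int|f_b|^2\tilde\chi_I^2\int|g_b|^2\tilde\chi_I^2\lesssim\beta .$$

Take $\beta=\delta^C$. At the cost of a power of $\delta$, we may keep one index $b(I)$ for each $I$, with $I$ in a well separated family. Let $\chi_I$ be a smooth cutoff equal to $1$ on $CI$. Replace $f$, $g$ and $f_{R_i}$ by
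$$\sum_I\chi_If_{b(I)}\,e(-c_2\xi_{b(I)}\cdot),\qquad\sum_I\chi_Ig_{b(I)}\,e(c_1\xi_{b(I)}\cdot),\qquad f_{R_i}\sum_I1_I\,e((c_2-c_1)\xi_{b(I)}\cdot).$$
The three phases cancel in the form. The first two functions have the required spectrum, up to a uniform error $O(1/\lambda)$.

Finally, split each spectrum into boundedly many short intervals. Remove the convolution with $\Psi_\lambda$ by choosing one translation. We obtain bounded functions $g_j$ with
$$\Big|\mathbb E_x\int\prod_{j=0}^ng_j(x+v_j(2^{-k}s))\,w(s)\,ds\Big|\gtrsim\delta^C.\tag{6.1}$$
For $j\ge1$, the spectrum of $g_j$ lies in an interval $\Omega_j$ of length $c\lambda/s_j$, inside $|\xi|\lesssim\lambda/s_j$. Because $\hat\Psi_\lambda$ vanishes near the origin, the coefficient norm satisfies
$$\Big\|\sum_{j\ge1}\xi_j\,v_j(2^{-k}\cdot)\Big\|\gtrsim\lambda\qquad\text{whenever }\xi_j\in3\Omega_j.\tag{6.2}$$
We may assume that $w$ is supported on one half-line.

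### 6.2. Passing to local characters

Call $g_j$ *simple*, with parameters $K_j$ and $\varepsilon_j$, if $g_j(y)=a(y)e(\xi_j(y)y)$ where:

- $|a|=1$, and $a$ is constant on the intervals of a grid of length $K_js_j/\lambda$;
- $\xi_j\in3\Omega_j$, and $\xi_j$ is constant on the intervals of a coarser grid of length $\varepsilon_js_j$.

**Lemma 6.1.** *Let $\delta^{-C}\le K_1\le\mathcal Q$. We may replace $g_1,\dots,g_n$ by simple functions with $K_j\ge K_1$ and $\varepsilon_j\ge1/\mathcal Q$. The bound (6.1) persists, with an exponent independent of $K_1$.*

*Proof.* Let $K_{j+1}/K_j$ be a large power of $1/\delta$. We replace $g_n,g_{n-1},\dots,g_1$ in turn.

At stage $j$, write the form as $\mathbb E\,g_jD$. Let $\Pi$ be a smooth nonnegative Fourier multiplier, equal to $1$ on $\Omega_j$ and supported in $2\Omega_j$. By Cauchy–Schwarz, (6.1) persists with $g_j=\Pi\bar D$. It suffices to show that this function correlates with a simple function $S$. Indeed, $\Pi S$ is an average of translates of $S$, so one translate will satisfy (6.1).

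Use the coordinate $z=v_{j-1}(2^{-k}s)/s_{j-1}$, or $z=s$ if $j=1$, and view the $v_l$ as functions of $z$. Substitute $x\to x-v_{j-1}(z)$ and remove $g_{j-1}$ by Cauchy–Schwarz. Then apply van der Corput's inequality in $z$, with increments $|h|\le H=\delta^{-C}K_j/\lambda$.

Each remaining factor $g_l(y_l)$ becomes $g_l(y_l+\zeta_l)\overline{g_l(y_l)}$, where
$$\zeta_l=(v_l-v_{j-1})(z+h)-(v_l-v_{j-1})(z).$$
Since $v_{j-1}$ is linear in $z$, we have $|\partial_z\zeta_l|\lesssim s_lH$ for $l\ge1$, and $\zeta_0$ does not depend on $z$.

Localize $z$ smoothly to windows of length $\eta$ around points $z_0$. Choose $\eta\ge1/\mathcal Q$ much smaller than $\delta^C/(\lambda H)$ and than $\delta^C\varepsilon_l$ for all $l>j$. With acceptable errors we can then make two replacements.

- For $l\le j$, replace $\zeta_l$ by its value at $z_0$. The error is $O(\eta\lambda H)$, by Bernstein's inequality.
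- For $l>j$, the factor equals $e(\xi_l(y_l)\zeta_l)$, except for a proportion $O(\lambda H/K_l)$ of points $x$. Freeze $z$ at $z_0$ in this expression. The product over $l>j$ becomes a unimodular step function $\theta(y_j)$, with jumps of density $O(\max_{l>j}1/(\varepsilon_ls_j))$.

What remains is a form attached to $V'=\{v_0,\dots,v_{j-2},v_j\}$. The function at $v_j$ is
$$F=\theta\cdot g_j(\cdot+\zeta_j)\,\overline{g_j}.$$
The form is $\gtrsim\delta^C\eta$ for a proportion $\gtrsim\delta^C$ of the pairs $(z_0,h)$.

For $j\geq2$, the set $V'$ is admissible, with top level $\{v_j\}$ attached at $0$. It has fewer points than $V$. The weight has $C^1$ norm $O(1/\eta)$. By induction, summed over dyadic frequencies, we may convolve the curve measure with $\Phi_{\lambda'}$ for some $\lambda'\le\mathcal Q$.

The last coordinate of $u$ enters only $F$. Hence the smooth average of $F$ at scale $s_j/\lambda'$ has mean modulus $\gtrsim\delta^C$. For $j=1$ the same conclusion is immediate, since $V'=\{v_1\}$.

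Choose $\varepsilon_j\ge1/\mathcal Q$ much smaller than $\delta^C/\lambda'$ and $\delta^C\varepsilon_l$. Then $\theta$ is constant on most intervals $I$ of length $\varepsilon_js_j$. Also $|\partial_h\zeta_j|\sim s_j$. Therefore
$$\mathbb E_I\ \mathbb E_{|\zeta|\le Cs_jH}\ \big|\mathbb E_{y\in I}\,g_j(y+\zeta)\overline{g_j(y)}\big|^2\gtrsim\delta^C .$$

Up to a negligible boundary term, the inner average is the normalized autocorrelation of $g_j1_I$. This is the Fourier transform of a positive measure of bounded mass. So for a proportion $\gtrsim\delta^C$ of the $I$, there is $\xi(I)$ with
$$\mathbb E_{y\in I}\big|\mathbb E_{|\zeta|\le Cs_jH}\,g_j(y+\zeta)e(-\xi(I)(y+\zeta))\big|\gtrsim\delta^C .$$
We have $\xi(I)\in3\Omega_j$, since otherwise the inner average would be $O(1/(\lambda H))$.

The same lower bound holds for the averages over a grid of the much shorter length $K_js_j/\lambda$. Choosing $a$ to match their arguments gives $S$. On the other intervals $I$, choose any $\xi(I)\in\Omega_j$ and choose $a$ in the same way. ∎

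### 6.3. Conclusion

Split the $s$-integral in (6.1) into windows of length $\delta^CK_1/\lambda$. For most $x$ and most windows, the integrand is $w$ times a constant multiple of $e(\sum_j\xi_jv_j(2^{-k}s))$. Integration by parts shows that
$$\Big|\sum_{j\ge1}\xi_j\big(x+v_j(2^{-k}s)\big)\,\frac d{ds}v_j(2^{-k}s)\Big|\le\delta^{-C}\frac{\lambda}{K_1}\tag{6.3}$$
for a proportion $\gtrsim\delta^C$ of the pairs $(x,s)$. We now apply Proposition 7.1 below, in one of two ways.

First take $K_1\le\mathcal Q$ large enough for the following argument, and suppose that $2^{-|k|}\ll\delta^C\min_j\varepsilon_j/K_1$. Let $i(j)$ be the level of $v_j$ and let $\bar v_j$ be its leading monomial. Write $x=x_*+\sum_i\sigma_ix_i$ with $x_i\in[0,1]$.

Changing the argument of $\xi_j$ by $O(2^{-|k|}s_j)$ rarely changes its value. So we may replace $v_j(2^{-k}s)$ by $s_j\bar v_j(s)$ in (6.3). We may also drop the variables $x_i$ with $i<i(j)$ from the argument of $\xi_j$. For some $x_*$, this is the hypothesis of Proposition 7.1 for the monomials $\bar v_j$ and the functions $s_j\xi_j$. Its conclusion contradicts (6.2).

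Otherwise $2^{|k|}\le\mathcal Q$. Repeat the construction with a larger $K_1\le\mathcal Q$, and use the variable $t=2^{-k}s$. Apply Proposition 7.1 with $d=1$ to the polynomials $v_j$ themselves. All changes of scale cost only $\mathcal Q$, and again we contradict (6.2). ∎

## 7. A sublevel set estimate

**Proposition 7.1.** *Let $v_1,\dots,v_n$ vanish at $0$ and satisfy (H). Assign them levels $i(j)\in\{1,\dots,d\}$ so that the spans of the different levels are linearly independent. Let $\xi_j:\mathbb R^d\to\mathbb R$ be bounded, measurable, and independent of $x_i$ for $i<i(j)$. Suppose that*
$$\Big|\sum_jv_j'(s)\,\xi_j\big(x+v_j(s)e_{i(j)}\big)\Big|\le\eta$$
*on a subset of $[-1/\delta,1/\delta]^{d+1}$ of measure at least $\delta$. Then there are values $b_j$ of $\xi_j$ with $\|\sum b_jv_j\|\le\mathcal Q\eta$.*

Call a set *large* if it has measure at least $1/\mathcal Q$ and lies in a ball of radius $\mathcal Q$. Write $a\approx b$ for $|a-b|\le\mathcal Q\eta$. Each of the boundedly many steps below may enlarge $\mathcal Q$. We use two facts repeatedly.

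- A polynomial of bounded degree that is $\approx0$ on a large set has coefficients $\approx0$ (Remez's inequality).
- A large set contains a large family of cubes of any fixed dimension along any coordinate (Cauchy–Schwarz).

All choices can be made from countable families, so no question of measurability arises.

### 7.1. Bracket functions

A *bracket function* is $L(y)=\sum_r\alpha_r\{\beta_ry\}$, with at most $\log\mathcal Q$ terms, where $\{\cdot\}$ is the fractional part. For boundedly many integers $|n_i|\le\mathcal Q$, the quantity $L(\sum n_iy_i)-\sum n_iL(y_i)$ takes at most $\mathcal Q$ values. So it is constant on a large subset of any large set. We call this *fixing the carries*.

We need one result from additive combinatorics, which rests on Sanders's theorem [Sa].

**Theorem 7.2** ([LSS, Lemma A.1]). *Let $\xi:\mathbb R\to\mathbb R^n$ be bounded and measurable. Suppose that*
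$$\xi(y)-\xi(y+\zeta)-\xi(y+\zeta')+\xi(y+\zeta+\zeta')\approx0$$
*for a large set of triples whose four points lie in a set $G$. Then on a large subset of $G$, each component of $\xi$ is $\approx b+L$, for a constant $b$ and a bracket function $L$.*

The lemma is stated there on $\{1,\dots,N\}$ and modulo $1$, with rational $\beta_r$ of denominator $O(N)$. Applying it to $\xi/M$ with $M$ very large gives the real-valued form. Approximating by step functions gives the form above.

Call $L$ *linear* if $L(y)\approx\theta y+b$ on a large set, and *trivial* if we can take $\theta=0$. The same approximation, with another $b$, then holds on a large subset of any large set. To see this, translate at random and fix the carries. Both classes are closed under linear combinations and fixed dilations of the variable.

Call $(L_j)$ *balanced* if every coefficient of the polynomial $\sum_jL_j(y)v_j(s)$ in $s$ is a trivial function of $y$.

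**Lemma 7.3.** *Let $(L_j)$ be balanced, and suppose that*
$$\sum_jv_j'(s)\big(b_j+L_j(v_j(s))\big)\approx0$$
*on a large set $S$. Then all $L_j$ are trivial. Moreover, for some $s_0\in S$,*
$$\sum_j\big(b_j+L_j(v_j(s_0))\big)v_j\approx0$$
*as a polynomial.*

*Proof.* We first show that all $L_j$ are linear, starting from the most dominant order. Let $a$ be the order under consideration. After shrinking $S$, the terms of more dominant order are $\approx$ polynomials in $s$.

Let $c_j$ be the leading coefficients of the $v_j$ of order $a$. The coefficient of $s^a$ in the balance condition shows that $\sum c_jL_j$ is linear. If only one $v_j$ has order $a$, we are done.

Suppose two do, say $v_1$ and $v_2$, and let $M$ be twice the largest degree. By averaging, there are distinct positive integers $n_0,\dots,n_M\le\mathcal Q$ with all $n_ih\in S$ for a large set of $h$. Write $v_j=\sum_kc_{jk}s^k$ and fix the carries. For each $i$, we get
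$$\sum_jv_j'(n_ih)\sum_kn_i^kL_j(c_{jk}h^k)\approx\text{a polynomial in }h,$$
where the sum runs over the terms not yet treated.

The left side is a polynomial in $n_i$. Extract its coefficient of $n_i^{2a-1}$ by Lagrange interpolation. Only the leading monomials of $v_1$ and $v_2$ contribute. So the bracket function $L(y)=c_1L_1(c_1y)+c_2L_2(c_2y)$ satisfies
$$L(y)\approx\sum_rA_r|y|^{r/a}$$
on a large set of constant sign, where $r$ runs over a bounded set of integers.

Choose distinct positive integers $n,n'\le\mathcal Q$ with $ny$ and $n'y$ in this set for a large set of $y$. After fixing the carries, $n'L(ny)-nL(n'y)$ is constant. By Remez's inequality, $A_r(n'n^{r/a}-nn'^{r/a})\approx0$ for $r\ne0$. Hence $A_r\approx0$ for $r\notin\{0,a\}$, and $L$ is linear.

Subtract $c_1L_1(c_2y)+c_2L_2(c_2y)$ from $L$ and fix the carries. This shows that $L_1((c_1-c_2)y)$ is linear. Hence so are $L_1$ and $L_2$.

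Now $b_j+L_j(y)\approx\theta_jy+b_j'$ at $y=v_j(s)$, for a large set of $s\in S$. The equation gives $\frac12\sum\theta_jv_j^2+\sum b_j'v_j\approx0$, and balance gives $\sum\theta_jv_j\approx0$. By Lemma 2.1 and finite dimensionality, $\theta\approx0$. Both claims follow. ∎

### 7.2. One level at a time

Fix a level $i$ and the variables $x_{i+1},\dots,x_d$, and write $x=x_i$. We study equations
$$\sum_{i(j)=i}v_j'(s)\,\xi_j(x+v_j(s))+F_x(s)+\psi(s)\approx0\quad\text{on a large set }E\subset\mathbb R^2.\tag{7.1}$$
Here $\psi$ is arbitrary, and
$$F_x(s)=\sum_{i(j)<i}v_j'(s)\big(b_{j,x}+L_{j,x}(v_j(s))\big)$$
with $(L_{j,x})_j$ balanced for each $x$.

Taking differences in $x$ gives an equation of the same form with $\psi=0$. Say that (7.1) has *order* $r$ if, for a large set of $(x,s,\zeta)$ with $\zeta\in\mathbb R^r$:

- all points $(x+\omega\cdot\zeta,s)$, $\omega\in\{0,1\}^r$, lie in $E$;
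- $\Delta_{\zeta_1}\cdots\Delta_{\zeta_r}\xi_j(x+v_j(s))\approx0$ for all $j$ on level $i$.

**Lemma 7.4.** *Equation (7.1) has order $O(1)$.*

*Proof.* After one difference we have $\psi=0$. Let $v_1$ have maximal degree on level $i$. It suffices to prove the claim for $\xi_1$ alone. We can then take differences, drop that term, and repeat.

Shrink $E$ so that, for each $x$, every fractional part occurring in $F_x$ stays in one short interval. Along a cube in $s$, its differences of order above $\deg v_j$ are then small integers, hence zero. So a bounded number of differences in $s$ annihilates $F_x$.

Put $D(y)=|\{s:(y-v_1(s),s)\in E\}|$. Shrink $E$ again so that $x+v_1(s)$ lies in $G=\{D\ge1/\mathcal Q\}$.

We manipulate equations $\sum_\alpha\Xi_\alpha(x+w_\alpha(s),s)\approx0$ valid on large sets. Each $\Xi_\alpha$ is polynomial in its second variable, and the polynomials $w_\alpha$ have nonconstant differences. All terms may depend on earlier increments, the $w_\alpha$ polynomially. One term, initially that of $\xi_1$, is distinguished. Its polynomial $w$ has maximal degree.

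A *round* consists of taking a large constant number of differences in $s$, then merging terms whose polynomials differ by a constant. The untranslated copy of the distinguished term stays distinguished. The first round removes $F_x$.

Before each later round, choose an undistinguished $w_\beta$ of minimal degree. Among these, choose one maximizing $\deg(w-w_\beta)$. Substitute $x\to x-w_\beta(s)$. The distinguished polynomial still has maximal degree, and the next round removes the term $\beta$.

For each degree, count the distinct leading coefficients of the $w_\alpha$. Differencing preserves this list, and each substitution lowers it lexicographically. So after boundedly many rounds only the distinguished term remains.

Its leading coefficient in the second variable changes only in rounds where $w=\theta s+\text{const}$. In such a round it is replaced by its iterated difference with increments $\theta h_1,\theta h_2,\dots$. The slope $\theta$ is a nonzero polynomial in the increments from the nonlinear rounds. So we may fix those increments with all such $|\theta|\ge1/\mathcal Q$.

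Remez's inequality in $s$ now gives $\Delta_{\zeta_1}\cdots\Delta_{\zeta_r}\xi_1(y)\approx0$ for a large family of cubes with vertices in $G$.

It remains to use one $s$ for all vertices. Let $\varphi$ be a triangle function of height $1$ and width $\mathcal Q\eta$, so that $\hat\varphi\ge0$. In terms of Gowers norms, we have shown
$$\int\big\|D\,e(\theta\xi_1)\big\|_{U^r}^{2^r}\,\hat\varphi(\theta)\,d\theta\ge1/\mathcal Q .$$
Write $D=\int1_E(\cdot-v_1(s),s)\,ds$, and apply the triangle inequality for $U^r$ and then Hölder's inequality. The same bound holds with $D$ replaced by $1_E(\cdot-v_1(s),s)$, integrated in $s$. This is the claim. ∎

**Lemma 7.5.** *On a large subset of $E$, we have $\xi_j(y)\approx b_j+L_j(y)$ at $y=x+v_j(s)$ for all $j$ on level $i$, with $(L_j)$ balanced.*

*Proof.* **Suppose first that (7.1) has order 2.** For a large set of $s$, Theorem 7.2 applies to the section $E_s$. It gives a subset, of measure at least some $\alpha\ge1/\mathcal Q$, on which every $\xi_j(x+v_j(s))$ has the required form. The bracket functions may depend on $s$.

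To remove this dependence, choose for each $j$ a maximal family of disjoint sets of measure at least $\alpha/2n$ on which $\xi_j$ has this form. It has at most $\mathcal Q$ members. By maximality, half of each subset above is covered for all $j$ simultaneously. Pigeonholing gives fixed $b_j$ and $L_j$.

To prove balance, take one difference $\zeta$ in $x$ and fix the carries. The terms of level $i$ become $v_j'(s)(L_j(\zeta)+\text{const})$. Apply Lemma 7.3 for fixed $(x,\zeta)$, and use the linear independence of the levels. It follows that $\sum_{i(j)=i}L_j(\zeta)v_j$ is $\approx$ a fixed polynomial for a large set of $\zeta$. So $(L_j)$ is balanced.

**Now suppose that (7.1) has order $r\ge3$.** For a large set of $\zeta\in\mathbb R^{r-2}$, the differenced equation has order 2 and $\psi=0$. By the first part, the differenced functions are given by balanced bracket functions.

Fix $x$, fix the carries, and apply Lemma 7.3. These bracket functions are trivial. So the differenced functions are all $\approx$ constant on a large subset, and the differenced equation has order 1. Hence (7.1) has order $r-1$.

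By Lemma 7.4, boundedly many such steps reach order 2. ∎

*Proof of Proposition 7.1.* Treat the levels $i=1,\dots,d$ in turn. The terms of higher level do not depend on $x_1,\dots,x_i$, so they form $\psi$. The terms of lower level already have the form $F_x$.

Apply Lemma 7.5. Then fix $x_i$, as a function of $x_{i+1},\dots,x_d$, and fix the carries. The terms of level $i$ now also have the form required of $F$ at the next level.

After level $d$, we have the hypothesis of Lemma 7.3. Each quantity $b_j+L_j(v_j(s))$ is $\approx$ a value of $\xi_j$, so that lemma gives the conclusion. ∎
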